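# The boundary rigidity problem for least areas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a compact Riemannian manifold with mean convex boundary from the least areas of hypersurfaces spanning regions of the boundary. The main result concerns smooth manifolds of dimension $3\le n\le 7$ that contain no closed minimal hypersurface. Such a manifold is determined up to isometry if each of its points lies on a unique and strictly stable minimizer, and it is not determined if these points fail to be dense. In particular, a single foliation by minimal hypersurfaces suffices. No analyticity, smallness or topological assumption is made. The second variation of the data leads to a Calderón problem with a conformal gauge on each minimizer. The new step is to show that the resulting conformal maps are restrictions of one ambient isometry.

## 1. Introduction

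### 1.1. Boundary rigidity

The boundary rigidity problem asks whether a compact Riemannian manifold is determined by the distances between its boundary points [Mi]. This holds for simple surfaces [PU], and in higher dimensions in the presence of a strictly convex foliation [SUV]. We consider the corresponding problem for areas.

We call $(M,g)$ *mean convex* if it is a smooth compact connected oriented Riemannian manifold of dimension $3\le n\le7$, with nonempty boundary whose mean curvature vector points strictly inward. A *region* is a smooth compact domain $A\subset\partial M$ with $\partial A\neq\emptyset$. The *least area function* is
$$
S_g(A)=\min\{\operatorname{area}_g(T):\ \partial T=\partial A,\ T\text{ is homologous to }A\},
$$
where $T$ ranges over integral currents in $M$. If a diffeomorphism $\Psi$ fixes the boundary, then $S_{\Psi^*g}=S_g$. The *generalized boundary rigidity problem* asks whether $S_g$ determines $(M,g)$ up to this invariance.

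In the AdS/CFT correspondence, the Ryu–Takayanagi formula [RT] identifies $S_g(A)$, up to a constant factor, with the entanglement entropy of $A$. The question is then whether boundary entropies determine the bulk metric. The following results are known.

- (a) Alexakis, Balehowsky and Nachman [ABN] proved uniqueness on three-dimensional balls when the metric is close to Euclidean, or when the ball is sufficiently thin or straight. They also outlined a proof for metrics with minimal foliations from all directions.
- (b) Cârstea, Lassas, Liimatainen and Tzou [CLLT, CLT] recovered an individual minimal surface in a three-manifold from the areas of nearby minimal surfaces.
- (c) Busch, Liimatainen, Salo and Tzou [BLST] treated conformal perturbations of real-analytic metrics, in any dimension $n\ge3$, under an ampleness condition.

In the physics literature, Bao, Cao, Fischetti and Keeler [BCFK] gave an argument for uniqueness in four-dimensional spacetimes.

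### 1.2. Conformal invariance

As observed in [ABN, BCFK], second variations of area are related to the Dirichlet-to-Neumann map (DN map) of the Jacobi operator
$$
L=\Delta_h+|\mathrm{II}|^2+\operatorname{Ric}(N,N)
$$
of a minimal hypersurface $(\Sigma,h)$ with unit normal $N$. We write $k=n-1$ for the dimension of $\Sigma$. Solutions of $Lu=0$ are called Jacobi fields.

An operator $\Delta_h+P$ with unknown metric and unknown potential has the same gauge freedom as the conformal Laplacian: one may change $h$ conformally and rescale the solutions. Lassas, Liimatainen and Salo [LLS] solved the Calderón problem for the conformal Laplacian on locally conformally real-analytic manifolds. They removed the gauge by using quotients of solutions as coordinates, which they called $Z$-coordinates. Analytic potentials are treated in [CLLTr]. For smooth coefficients we use two recent theorems.

**Theorem A** ([OAI, Corollary 1.2]). *Let $h_1,h_2$ be smooth metrics on the same compact connected manifold of dimension at least three with nonempty boundary. Suppose that the Dirichlet energies of harmonic extensions agree for all smooth boundary values. Then $h_1=F^*h_2$ for a diffeomorphism $F$ fixing the boundary pointwise.*

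**Theorem B** ([CLT, Theorem 1.1]). *Let $(\Sigma_j,h_j)$ be smooth compact connected oriented surfaces with the same boundary. Suppose that $P_j$ are smooth, that zero is not a Dirichlet eigenvalue of $\Delta_{h_j}+P_j$, and that the two DN maps agree. Then there are a diffeomorphism $F:\Sigma_1\to\Sigma_2$ fixing the boundary and a smooth $\lambda>0$ with $F^*h_2=\lambda h_1$ and $P_1=\lambda\,P_2\circ F$.*

Both are taken from preprints and used as stated. Theorem A is needed only for $n\ge4$, and Theorem B only for $n=3$.

These theorems determine each minimal hypersurface only up to a conformal map. They give no information on how different hypersurfaces are placed relative to each other. Recovering that information is the subject of this paper.

### 1.3. Inverse problem for least areas

We call $(M,g)$ *nontrapping* if it contains no closed embedded minimal hypersurface. Roughly speaking, a point is *visible* if it lies on a minimizer that is unique and strictly stable; see Definition 1.5. In all statements $\partial M_1=\partial M_2=\partial M$ as smooth manifolds. Our main result is the following.

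**Theorem 1.1.** *Let $(M_1,g_1)$ be mean convex and nontrapping.*

*(a) Suppose that every point of $M_1$ is visible. If $(M_2,g_2)$ is any mean convex manifold with $S_{g_1}=S_{g_2}$, then there is an isometry $\Psi:M_1\to M_2$ with $\Psi|_{\partial M}=\mathrm{Id}$.*

*(b) Suppose that the visible points are not dense. Then there is a metric $g_2$ on $M_1$, equal to $g_1$ near the boundary and not isometric to $g_1$, with $S_{g_1}=S_{g_2}$.*

In (a) neither the topology of $M_2$ nor its boundary metric is assumed known, and $M_2$ may be trapping. The theorem leaves one case undecided, namely when the visible points are dense but do not fill $M_1$.

We call a hypersurface *proper* if it is compact, embedded and two-sided, has no closed components, and meets $\partial M$ transversally and exactly along its own boundary.

**Corollary 1.2.** *Let $(M_1,g_1)$ be mean convex. Suppose that $f\in C^\infty(M_1)$ has no critical points, and that $\{f=t\}$ is a proper minimal hypersurface for $\min f<t<\max f$. Then the conclusion of Theorem 1.1(a) holds.*

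The proofs rest on a local result, which needs no nontrapping condition.

**Theorem 1.3.** *Let $(M_j,g_j)$ be mean convex, and let $A$ be a regular region for $g_1$. Suppose that $g_1$ and $g_2$ induce the same metric on $\partial M$ near $\partial A$, and that $S_{g_1}=S_{g_2}$ on a $C^\infty$ neighborhood of $A$. Then $A$ is regular for $g_2$. Moreover, there is an isometry from a neighborhood of the minimizer $\Sigma_A^1$ in $M_1$ onto a neighborhood of $\Sigma^2_A$ in $M_2$, equal to the identity on $\partial M$.*

On three-dimensional balls the obstruction in Theorem 1.1(b) disappears if one also observes discs that do not minimize area. Let $\mathcal D_g$ be the set of pairs $(A,\theta)$, where $A\subset\partial M$ is a disc and $\theta$ is the contact angle along $\partial A$ of an embedded minimal disc with boundary $\partial A$. This is the analogue of the scattering relation for geodesics.

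**Theorem 1.4.** *Let $(M_j,g_j)$, $j=1,2$, be mean convex nontrapping three-dimensional balls. If $S_{g_1}=S_{g_2}$ and $\mathcal D_{g_1}=\mathcal D_{g_2}$, then there is an isometry $M_1\to M_2$ fixing the boundary.*

### 1.4. Visible points

A minimizer for $A$ is a smooth hypersurface, by the regularity theory recalled in Section 2. Its *nonclosed part* is the union of its components with nonempty boundary. On a nontrapping manifold this is the whole minimizer.

**Definition 1.5.** A region $A$ is *regular* if all minimizers for $A$ have the same nonclosed part $\Sigma_A$, and the first Dirichlet eigenvalue of $-L$ on $\Sigma_A$ is positive. A point is *visible* if it belongs to $\Sigma_A$ for some regular $A$.

We will see that regular regions are dense and that all boundary points are visible. Open sets that minimizers avoid are known in physics as entanglement shadows [FJKMY].

### 1.5. Outline of proof

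The proof has four parts.

1. We determine the boundary metric and show that regularity of a region can be read from $S_g$.
2. For a regular region, Theorems A and B give a conformal map $F$ between the two minimizers which matches Jacobi fields up to a common factor.
3. We vary the region in a finite-dimensional family. In $Z$-coordinates the maps $F$ depend smoothly on the parameters. Their variation is a vector field that depends only on the $1$-jet of the corresponding Jacobi field, and conformality forces it to vanish. The maps $F$ therefore fit together to an ambient map. The relation between the gauge factors shows that this map is an isometry.
4. The local isometries obtained from different minimizers need not be compatible a priori. We continue them inward along the mean curvature flow of the boundary.

The third part is in the spirit of the classical Lie–Bäcklund theory of contact transformations. The fourth is modelled on the layer stripping in [SUV]. The following example shows that the third part is not a formal consequence of the second.

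**Example.** A piece of minimal surface in $\mathbb R^3$ with injective Gauss map is described by its support function $p$, which solves $\Delta_{\mathbb S^2}p+2p=0$. Fix a small solution $p_0$ that is not the restriction of a linear function. The correspondence $p\mapsto p+p_0$ takes minimal surfaces to minimal surfaces. It is conformal on each of them, since it preserves the Gauss map, and it preserves all Jacobi fields. However, the displacement of a point depends on the tangent plane, so the correspondence is not induced by a map of $\mathbb R^3$. We will see that such behavior is impossible for $n\ge4$, and that for $n=3$ it is excluded by the boundary condition.

## 2. Boundary determination

The first step is the recovery of the boundary metric.

**Lemma 2.1.** *If $(M_j,g_j)$ are mean convex and $S_{g_1}=S_{g_2}$, then $g_1$ and $g_2$ induce the same metric on $\partial M$.*

We use the following standard facts on the oriented Plateau problem in a mean convex manifold [Si, Al, HS]. They require $n\le7$.

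- **(M1)** Minimizers exist. Each is a smooth compact embedded minimal hypersurface of multiplicity one, with boundary $\gamma=\partial A$. It meets $\partial M$ transversally and only along $\gamma$. Together with $A$ it bounds a set $E\subset M$.
- **(M2)** If $E$ and $E'$ correspond to minimizers for $A$, then so do $E\cap E'$ and $E\cup E'$.
- **(M3)** If $A_i\to A$ smoothly, then any sequence of minimizers for $A_i$ has a subsequence converging smoothly, up to the boundary and with multiplicity one, to a minimizer for $A$.

Let $\mathbf n$ be the outer unit normal of $\partial M$, and let $\eta$ be the outer unit normal of $A$ in $\partial M$. The outer conormal $\nu$ of the hypersurface and its normal $N$ pointing out of $E$ are given along $\gamma$ by
$$
\nu=\cos\theta\,\eta+\sin\theta\,\mathbf n,\qquad N=\sin\theta\,\eta-\cos\theta\,\mathbf n .
$$
Here $\theta\in(0,\pi)$ is the *contact angle*, that is, the opening angle of $E$. By unique continuation, a proper minimal hypersurface is determined by $\gamma$ and $\theta$.

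Consider a variation of a minimal hypersurface whose velocity $X=uN+T$, with $T$ tangential, is tangent to $\partial M$ along $\gamma$. Then $u=\sin\theta\,\langle X,\eta\rangle$ on $\gamma$, and
$$
\frac{d}{dt}\operatorname{area}=\int_\gamma\cos\theta\,\langle X,\eta\rangle\,d\gamma. \tag{2.1}
$$
We have $\cos\theta=-\langle N,\mathbf n\rangle$ and $\nabla_tN=-\nabla u+\nabla_TN$. Hence, on $\gamma$,
$$
\frac{d}{dt}\cos\theta=\sin\theta\,\partial_\nu u+\langle X,Q\rangle, \tag{2.2}
$$
where the vector field $Q$ along $\gamma$ does not depend on the variation. If the variation is through minimal hypersurfaces, then $Lu=0$. For a regular region we write $\Lambda:u|_\gamma\mapsto\partial_\nu u|_\gamma$ for the DN map of $L$ on $\Sigma_A$.

**Lemma 2.2.** *Let $A$ be regular, and let $A_s$, $s\in\mathbb R^m$, be a smooth family with $A_0=A$. For small $s$ the region $A_s$ is regular. Both $\Sigma_{A_s}$ and $S_g(A_s)$ depend smoothly on $s$, and the derivative of $S_g(A_s)$ is given by (2.1).*

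*Proof.* The implicit function theorem gives a smooth family of strictly stable minimal hypersurfaces $\Sigma_s$ with boundary $\partial A_s$, unique near $\Sigma_A$. By (M3), for small $s$ every minimizer for $A_s$ has the form $\Sigma_s\cup C_s$, with $C_s$ closed or empty.

The cycles $\Sigma_s-A_s$ are all homologous, and hence so are the cycles $C_s$. Each $C_s$ has least area in its homology class, since otherwise it could be replaced by a smaller cycle. Thus $S_g(A_s)=\operatorname{area}(\Sigma_s)+\mathrm{const}$. ∎

**Lemma 2.3.** *Let $X$ be a vector field on $M$ tangent to $\partial M$, with flow $\Phi_t$, and put $A_t=\Phi_t(A)$. Suppose that $\langle X,\eta\rangle\ge0$ on $\gamma$, with strict inequality on a dense subset.*

*(a) If $S_g(A_t)\ge S_g(A)+at-Ct^2$ for some constants $a,C$ and all small $|t|$, then $A$ is regular.*

*(b) The region $A_t$ is regular for almost every $t$.*

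*(c) Every point of $\partial M$ is visible.*

*Proof.* (a) If $T$ is a minimizer for $A$, then $\Phi_t(T)$ is a competitor for $A_t$. Using both signs of $t$ in (2.1), we get
$$
\int_\gamma\cos\theta\,\langle X,\eta\rangle\,d\gamma=a
$$
for every minimizer. Given two minimizers, their contact angles lie between those of $E\cap E'$ and $E\cup E'$. By (M2) the identity holds for these two extreme angles, so they are equal. Thus all minimizers have the same contact angle, and hence the same nonclosed part $\Sigma$.

A minimizer is stable. Suppose that the first Dirichlet eigenvalue of a component of $\Sigma$ is zero, with eigenfunction $\varphi>0$. Deform $T$ with velocity $\varphi N$ on that component, keeping the boundary fixed. Call the result $T_r$, and set $\mathcal A(t,r)=\operatorname{area}(\Phi_t(T_r))$.

At the origin $\partial_r\mathcal A=\partial_r^2\mathcal A=0$. The mean curvature of $T_r$ is $O(r^2)$, so (2.1), (2.2) and the Hopf lemma give
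$$
c_1:=\partial_r\partial_t\mathcal A(0,0)=\int_\gamma\sin\theta\,\partial_\nu\varphi\,\langle X,\eta\rangle\,d\gamma<0 .
$$
For each fixed $\beta$ we therefore have
$$
S_g(A_t)\le\mathcal A(t,\beta t)=S_g(A)+at+(c_0+\beta c_1)t^2+O(t^3),
$$
with $c_0$ independent of $\beta$. For large $\beta$ this contradicts the hypothesis.

(b) Moving a minimizer for $A_t$ by the flow shows that
$$
S_g(A_{t+h})\le S_g(A_t)+a_th+Ch^2,
$$
with $C$ locally uniform in $t$. Thus $t\mapsto S_g(A_t)$ is locally semiconcave, and it has a second order Taylor expansion at almost every $t$. The hypothesis on $X$ is preserved by its own flow, so (a) applies at every such $t$.

(c) Given $q\in\partial M$, choose $A$ with $q\in\partial A$. Choose $X$ with $X(q)=0$ and $\langle X,\eta\rangle>0$ on $\gamma\setminus\{q\}$. Then $q\in\partial A_t$ for all $t$, and (b) applies. ∎

*Proof of Lemma 2.1.* We first recover the area element $dS$ of $\partial M$. Take a boundary chart $(x',x^n)$ centered at $q$ in which $g$ is Euclidean at $q$. Given $\varepsilon>0$, choose a cutoff $\chi(r)\in[0,1]$ with small support, equal to one near zero, such that $|r\chi'(r)|\le\varepsilon$.

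The map $\pi(x)=\chi(|x|)x'$ from $M$ to $\mathbb R^{n-1}$ is $(1+2\varepsilon)$-Lipschitz if the support is small enough. The form $\pi^*(dx^1\wedge\dots\wedge dx^{n-1})$ is closed, so its integral over a minimizer equals its integral over $A$. For small coordinate balls $A$ about $q$, it follows that $S_g(A)$ is at least $(1+2\varepsilon)^{1-n}$ times the Euclidean area of $A$. Also $S_g(A)\le\operatorname{area}_g(A)$. Hence $S_g(A)/\operatorname{area}_g(A)\to1$ as the balls shrink, and $dS_1=dS_2$.

Next let $A=\{\rho\le0\}$ be regular for both metrics. The density $\langle X,\eta\rangle\,d\gamma$ in (2.1) is the contraction of $dS$ with $X$, so it is the same for both metrics. By Lemma 2.2, the two contact angles agree for $A$ and for all nearby regions.

Fix $X$ tangent to $\partial M$ with $X\rho=1$ on $\gamma$, and move $\gamma$ with velocity $fX$, where $f\in C^\infty(\gamma)$. By (2.2), the operator
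$$
f\mapsto\sin\theta\;\Lambda_j\!\left(\frac{f\sin\theta}{|d\rho|_j}\right)+\langle X,Q_j\rangle_j\, f
$$
does not depend on $j$. The principal symbol of $\Lambda_j$ is the norm on $T^*\gamma$. For $\alpha=d\rho$ and any covector $\beta$ of $\partial M$ at the same point, this gives
$$
\frac{|\alpha\wedge\beta|_1}{|\alpha|_1^2}=\frac{|\alpha\wedge\beta|_2}{|\alpha|_2^2}.
$$
By Lemma 2.3(b), the directions $\alpha$ arising in this way are dense in $T^*\partial M$. The identity therefore holds for all $\alpha\neq0$. Interchanging independent $\alpha$ and $\beta$ shows that the two boundary metrics are conformal. They have the same area element, so they are equal. ∎

## 3. Jacobi fields agree up to a conformal map

We now apply the Calderón problem on a single minimizer.

**Proposition 3.1.** *Let $A$ be regular for both metrics. Suppose that the boundary metrics agree near $\partial A$, and that $S_{g_1}=S_{g_2}$ near $A$. Write $(\Sigma_j,h_j)$ for the two hypersurfaces $\Sigma_A^j$ with their induced metrics. Then their contact angles agree. Moreover, there are a diffeomorphism $F:\Sigma_1\to\Sigma_2$ fixing the boundary and smooth positive functions $\kappa,\lambda$ on $\Sigma_1$ such that*
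$$
F^*h_2=\lambda h_1,\qquad u_2\circ F=\kappa u_1,\qquad \kappa^2\lambda^{(k-2)/2}=1, \tag{3.1}
$$
*whenever $u_1,u_2$ are Jacobi fields with the same boundary values.*

*Proof.* By Lemma 2.2 and (2.1), the contact angles agree for all regions near $A$. Apply (2.2) with $X=f\eta/\sin\theta$. This gives
$$
\Lambda_1f-\Lambda_2f=qf \tag{3.2}
$$
for a smooth function $q$ on $\gamma$ that does not depend on $f$.

Suppose first that $k\ge3$. Let $w_j$ be the Jacobi field with boundary value one. It is positive by strict stability. Put
$$
\hat h_j=w_j^{4/(k-2)}h_j .
$$
Then $u$ is a Jacobi field exactly when $\operatorname{div}(w_j^2\nabla(u/w_j))=0$, that is, when $u/w_j$ is $\hat h_j$-harmonic. The DN map of $\hat h_j$ is $f\mapsto\Lambda_jf-f\Lambda_j1$, which is independent of $j$ by (3.2).

The manifolds $\Sigma_j$ are not yet known to be diffeomorphic. Lemma A.1 extends Theorem A to this situation and gives a boundary-fixing isometry $F:(\Sigma_1,\hat h_1)\to(\Sigma_2,\hat h_2)$. Now (3.1) holds with $\kappa=(w_2\circ F)/w_1$ and $\lambda=\kappa^{-4/(k-2)}$.

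Suppose next that $k=2$. On a surface, the DN map of $\Delta_h+P$ equals $(-\Delta_\gamma)^{1/2}$ modulo an operator of order $-1$. Hence $q=0$.

Let $f\ge0$ be nonzero and supported in one boundary circle. By the maximum principle and the Hopf lemma, $\Lambda_jf$ is negative on the other boundary circles of the same component of $\Sigma_j$. It is zero on all remaining circles. Thus the components of $\Sigma_1$ and $\Sigma_2$ correspond and have the same boundaries. Theorem B, applied to each pair of components, gives (3.1) with $\kappa=1$. ∎

## 4. Determination near a minimal hypersurface

In this section we pass from conformal maps of hypersurfaces to an ambient isometry. The argument applies in every dimension $n\ge3$ and uses neither stability nor mean convexity.

Let $\Sigma(s)$, with $s$ near $0$ in $\mathbb R^m$, be a smooth family of proper minimal hypersurfaces. For $a\in\mathbb R^m$, let $u_a$ be its normal velocity in the direction $a$. This is a Jacobi field depending linearly on $a$. We call the family *rich* if the following hold at $s=0$.

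- **(R1)** At each $x\in\Sigma(s)$, the $2$-jets of the functions $u_a$ fill the hyperplane of jets satisfying $Lu(x)=0$.
- **(R2)** The map $Z=[u_{e_1}:\dots:u_{e_m}]$ is an embedding of $\Sigma(s)$ into $\mathbb{RP}^{m-1}$.

Both conditions then hold for all small $s$. By (R1), the value, the differential and the trace-free Hessian of $u_a$ at a point can be prescribed freely.

**Proposition 4.1.** *Let $\Sigma_j(s)\subset M_j$ be smooth families of proper minimal hypersurfaces with the same boundaries, and let $\Sigma_1(s)$ be rich. Suppose that for each $s$ there are a diffeomorphism $F_s:\Sigma_1(s)\to\Sigma_2(s)$ fixing the boundary and positive functions $\kappa_s,\lambda_s$ such that (3.1) holds for all the pairs $u_{1,a},u_{2,a}$.*

*Then, for small $\delta$, the sets $U_j=\bigcup_{|s|<\delta}\Sigma_j(s)$ are open in $M_j$. There is an isometry $\Psi:U_1\to U_2$ with $\Psi=F_s$ on $\Sigma_1(s)$.*

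### 4.1. $Z$-coordinates

The factor $\kappa_s$ cancels in projective coordinates, so the maps $Z_j$ of the two families satisfy $Z_2\circ F_s=Z_1$. Hence $(s,x)\mapsto(s,Z_j(s,x))$, $j=1,2$, are smooth embeddings with the same image. It follows that
$$
F_s=Z_2(s,\cdot)^{-1}\circ Z_1(s,\cdot)
$$
is smooth jointly in $(s,x)$. The same is then true of $\kappa$ and $\lambda$. This is the use of quotients of solutions introduced in [LLS].

Choose a smooth parametrization $I_1(s,\cdot):\Sigma\to\Sigma_1(s)$ by a fixed manifold $\Sigma$, and set $I_2(s,\cdot)=F_s\circ I_1(s,\cdot)$. We pull all objects back to $\Sigma$ and abbreviate $u_a=u_{1,a}$ and $h=h_1$. Then $h_2=\lambda h$, and
$$
\partial_aI_1=u_aN_1+dI_1(T_{1,a}),\qquad \partial_aI_2=\kappa u_aN_2+dI_2(T_{2,a}), \tag{4.1}
$$
with vector fields $T_{j,a}$ on $\Sigma$. The difference
$$
Y_a=T_{2,a}-T_{1,a}
$$
measures the failure of the maps $F_s$ to fit together. We show that it vanishes.

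### 4.2. Dependence on jets

**Lemma 4.2.** *For each $s$ there are a smooth $h$-symmetric endomorphism field $B$ and a smooth vector field $V$ on $\Sigma$ such that*
$$
Y_a=B\nabla u_a+u_aV\qquad\text{for all }a\in\mathbb R^m. \tag{4.2}
$$
*Moreover, $B=0$ on $\partial\Sigma$.*

*Proof.* Consider any family with $\partial_aI=u_aN+dI(T_a)$. Differentiating $u_b=\langle\partial_bI,N\rangle$ and antisymmetrizing gives
$$
\partial_au_b-\partial_bu_a=\langle\partial_bI,\nabla_aN\rangle-\langle\partial_aI,\nabla_bN\rangle .
$$
We have $\nabla_aN=-\nabla u_a+\nabla_{T_a}N$, and the second fundamental form is symmetric. Therefore
$$
\partial_au_b-\partial_bu_a=T_au_b-T_bu_a .
$$
Apply this identity to both families in (4.1), at a point where $u_a=u_b=0$. Derivatives of $\kappa$ do not contribute there. Dividing the second identity by $\kappa$ and subtracting the first, we obtain
$$
Y_au_b=Y_bu_a\qquad\text{wherever }u_a=u_b=0. \tag{4.3}
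$$

Suppose that $u_b$ and $du_b$ both vanish at $x$. Then $du_a(Y_b)=0$ at $x$ for every $a$ with $u_a(x)=0$. By (R1) this forces $Y_b(x)=0$. Thus the linear map $a\mapsto Y_a(x)$ factors through the $1$-jet of $u_a$ at $x$. This proves (4.2), and the coefficients are smooth because $a\mapsto j^1u_a$ is a surjective bundle map. Substituting (4.2) into (4.3) shows that $B$ is symmetric.

For $x\in\partial\Sigma$ we have $I_1(s,x)=I_2(s,x)$ for all $s$. If $u_a(x)=0$, then the common vector $\partial_aI_j(s,x)$ is tangent both to $\partial M$ and to the hypersurface. It is therefore tangent to the common boundary, and $T_{1,a}(x)=T_{2,a}(x)$. Since $du_a(x)$ is arbitrary, $B(x)=0$. ∎

### 4.3. Conformality

**Lemma 4.3.** *We have $Y_a=0$ for all $a$.*

*Proof.* The induced metrics vary according to
$$
\partial_ah_j=\mathcal L_{T_{j,a}}h_j+2u_{j,a}\mathrm{II}_j .
$$
Differentiating $h_2=\lambda h$, we find that
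$$
\mathcal L_{Y_a}h\ \text{ is a multiple of }h\text{ at every point where }u_a=0. \tag{4.4}
$$

Fix a point $x$ and a trace-free symmetric matrix $H$. By (R1) we can choose $a$ with $u_a(x)=0$, $du_a(x)=0$ and $\nabla^2u_a(x)=H$. By (4.2) and (4.4), $BH+HB$ is a multiple of the identity.

Diagonalize $B(x)$ in an orthonormal basis, with eigenvalues $b_i$, and take $H=e_i\otimes e_l+e_l\otimes e_i$ with $i\ne l$. Then $BH+HB=(b_i+b_l)H$, which is trace-free. Hence
$$
b_i+b_l=0\qquad(i\ne l).
$$

If $k\ge3$, this gives $B=0$ everywhere. By (4.4), the symmetric product of $du_a$ and $V$ is then a multiple of $h$ wherever $u_a=0$. Taking $du_a$ nonzero and orthogonal to $V$ gives $V=0$.

If $k=2$, we have shown only that $B$ is trace-free. In an isothermal coordinate $z$, the $\partial_z$-component of $Y_a$ has the form
$$
\zeta=b\,\partial_zu_a+v\,u_a ,
$$
where the complex functions $b$ and $v$ represent $B$ and $V$. Condition (4.4) says that $\partial_{\bar z}\zeta=0$ wherever $u_a=0$. At such points the Jacobi equation gives $\partial_z\partial_{\bar z}u_a=0$, so
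$$
(\partial_{\bar z}b)\,\partial_zu_a+v\,\overline{\partial_zu_a}=0 .
$$
The complex number $\partial_zu_a$ is arbitrary. Hence $v=0$ and $\partial_{\bar z}b=0$.

Thus $b\,\partial_z\otimes\partial_z$ is a holomorphic tensor field on $\Sigma$. It vanishes on the boundary by Lemma 4.2, and every component of $\Sigma$ has boundary. Therefore $b=0$. ∎

### 4.4. The ambient isometry

*Proof of Proposition 4.1.* By (4.1) and Lemma 4.3,
$$
dI_2=\mathcal E\circ dI_1, \tag{4.5}
$$
where $\mathcal E(s,x)$ is the linear isomorphism that equals $dF_s$ on $T\Sigma_1(s)$ and sends $N_1$ to $\kappa N_2$.

By (R1), both $I_j$ are submersions, and so are their restrictions to $\partial\Sigma$, viewed as maps into the boundary. In particular the sets $U_j$ are open. By (4.5), the differentials $dI_1$ and $dI_2$ have the same kernel.

Using a partition of unity, choose a smooth map $a:\Sigma\to\mathbb R^m$ with $u_{a(x)}(0,x)=1$. For small $|t|$ the maps
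$$
J_j(t,x)=I_j(ta(x),x)
$$
are diffeomorphisms onto neighborhoods of $\Sigma_j(0)$ in $M_j$. Put $\Psi=J_2\circ J_1^{-1}$.

The slice $\{(ta(x),x)\}$ is a transversal to the common foliation by the fibers of $I_1$ and $I_2$. Every point near $\{0\}\times\Sigma$ is therefore joined to the slice within its fiber. It follows that $I_2=\Psi\circ I_1$ for small $s$, and that $d\Psi=\mathcal E(s,x)$ at $I_1(s,x)$.

Fix an interior point $p=I_1(s,x)$. For every $(s',x')$ in the fiber over $p$, the map $d\Psi_p$ sends $N_1^\perp$ onto $N_2^\perp$ and sends $N_1$ to a multiple of $N_2$. Thus $N_1(s',x')$ is an eigenvector of $\Psi^*g_2$ relative to $g_1$.

The tangent vectors of the fiber are $(a,-T_{1,a})$ with $u_a(x)=0$, and the derivative of $N_1$ along such a vector is $-\nabla u_a$. By (R1), these eigenvectors fill an open subset of the unit sphere at $p$. Hence $\Psi^*g_2$ is a multiple of $g_1$ at $p$.

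Evaluating this multiple on tangential and on normal vectors gives $\lambda=\kappa^2$. The last identity in (3.1) now reads $\lambda^{k/2}=1$. Thus $\Psi^*g_2=g_1$ in the interior, and by continuity up to the boundary. ∎

*Proof of Theorem 1.3.* By Lemma 2.2, the function $S_{g_1}$ is smooth along any flow of $A$. Since $S_{g_2}=S_{g_1}$ near $A$, Lemma 2.3(a) shows that $A$ is regular for $g_2$.

Choose Jacobi fields $u^1,\dots,u^m$ on $\Sigma^1_A$ as in Lemma B.1. Let $A_s$ be the region obtained by moving each $q\in\partial A$ to
$$
\exp^{\partial M}_q\Big(\sum_i s_i\,\frac{u^i(q)}{\sin\theta(q)}\,\eta(q)\Big).
$$
For small $s$ it is regular for both metrics, and $\Sigma_j(s)=\Sigma^j_{A_s}$ are smooth families. At $s=0$ the normal velocities of $\Sigma_1(s)$ are the functions $u^i$, so this family is rich.

Proposition 3.1 applies to each $A_s$. The contact angles agree, so $u_{1,a}$ and $u_{2,a}$ have the same boundary values and satisfy (3.1). Proposition 4.1 completes the proof. ∎

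## 5. Proof of the main result

We call an open set $U\subset M_1$ *matched* if it is a union of proper minimal hypersurfaces and carries a smooth map $\Psi_U:U\to M_2$ with the following properties:

- $\Psi_U^*g_2=g_1$;
- $\Psi_U$ is the identity on $U\cap\partial M$;
- $\Psi_U$ maps interior points to interior points.

The proof of Theorem 1.3 produces a matched set containing $\Sigma_A^1$.

Two minimal hypersurfaces may cross far from the boundary even though their boundaries are disjoint. It is therefore not clear that different maps $\Psi_U$ agree on overlaps. The nontrapping condition is used at this point.

**Proposition 5.1.** *Let $M_1,M_2$ be mean convex, and let $M_1$ be nontrapping. If $M_1$ is covered by matched sets, then there is an isometry $M_1\to M_2$ fixing the boundary.*

### 5.1. The arrival time

Under level set mean curvature flow, $\partial M_1$ moves strictly inward. If the flow does not sweep out $M_1$ in finite time, then it leaves behind closed minimal hypersurfaces, which are smooth for $n\le7$ [W3, Theorems 3.1 and 11.1].

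On a nontrapping manifold the flow therefore has a continuous arrival time $\tau:M_1\to[0,\infty)$, which vanishes exactly on the boundary. This function is a viscosity solution of the level set equation [ES, Il]. We use only the following consequence. If $\phi$ is smooth and $\tau-\phi$ has a local minimum at an interior point, then at that point
$$
\Delta\phi-\nabla^2\phi(e,e)\le-1 \tag{5.1}
$$
for some $e$ with $|e|\le1$, where $e=\nabla\phi/|\nabla\phi|$ if $\nabla\phi\neq0$. In particular, $\tau$ has no interior local minimum.

**Lemma 5.2.** *If $\Sigma\subset M_1$ is a proper minimal hypersurface and $t>0$, then every component of $\Sigma\cap\{\tau<t\}$ meets $\partial M$.*

*Proof.* Suppose that a component $C$ does not. Then $\overline C$ is compact in the interior of $\Sigma$, we have $\tau=t$ on $\overline C\setminus C$, and $t_0=\min_{\overline C}\tau<t$.

Let $d$ be the signed distance to $\Sigma$. Minimize $\tau+d^4/\varepsilon$ over a thin closed normal tube over $\overline C$, and let $x_\varepsilon$ be a minimum point. The minimum is at most $t_0$. Hence $d(x_\varepsilon)\to0$ as $\varepsilon\to0$, and then $\tau(x_\varepsilon)\to t_0$ and $d(x_\varepsilon)^4/\varepsilon\to0$. For small $\varepsilon$, the point $x_\varepsilon$ is therefore interior to the tube.

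Apply (5.1) with $\phi=-d^4/\varepsilon$. If $d(x_\varepsilon)=0$, the left side is zero. Otherwise it equals $-4d^3\Delta d/\varepsilon$. Since $\Sigma$ is minimal, $\Delta d=O(d)$, and this expression tends to zero. Both cases contradict (5.1). ∎

### 5.2. Continuation of the isometry

*Proof of Proposition 5.1.* We use repeatedly that two local isometries on a connected set agree if they have the same $1$-jet at one point. This applies in particular if both are the identity on an open piece of the boundary.

Call $t>0$ *good* if $\{\tau<t\}$ carries a local isometry $\Psi$ into $M_2$ that is the identity on $\partial M$. We claim that in this case
$$
\Psi=\Psi_U\quad\text{on }U\cap\{\tau<t\}\qquad\text{for every matched }U. \tag{5.2}
$$
Indeed, a point of this set lies on a proper minimal hypersurface contained in $U$. By Lemma 5.2, it is joined to $\partial M$ by a path in $U\cap\{\tau<t\}$, and (5.2) follows. In particular, $\Psi$ is unique and maps interior points to interior points.

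Near a boundary point, any $\Psi_U$ coincides with the map that identifies the boundary normal coordinates of $M_1$ and $M_2$. By compactness, this map is an isometry on a collar. Thus small $t$ are good.

Suppose that the supremum $t_*$ of the good values is finite. By uniqueness $t_*$ is good, and $K=\{\tau=t_*\}$ is a nonempty compact subset of the interior. Choose $r>0$ so small that, for each $p\in K$, the ball $B(p,3r)$ is strongly convex and lies in some matched set. Let $\Psi_p$ be the corresponding map on this ball. By (5.2),
$$
\Psi_p=\Psi\quad\text{on }B(p,3r)\cap\{\tau<t_*\}.
$$

If $B(p,r)$ meets $B(p',r)$, then $p'\in B(p,3r)$. Since $p'$ is not a local minimum of $\tau$, the connected set $B(p,3r)\cap B(p',3r)$ meets $\{\tau<t_*\}$. Hence $\Psi_p=\Psi_{p'}$ on that set.

The maps $\Psi_p|_{B(p,r)}$ therefore extend $\Psi$ to a neighborhood of $\{\tau\le t_*\}$. This neighborhood contains $\{\tau<t\}$ for some $t>t_*$, which is a contradiction.

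We obtain a local isometry $\Psi:M_1\to M_2$ that preserves the interior and the boundary. It is a covering map, since $M_1$ is compact and $M_2$ is connected. Each boundary point has exactly one preimage, so $\Psi$ is a diffeomorphism. ∎

*Proof of Theorem 1.1.* (a) The boundary metrics agree by Lemma 2.1. By Theorem 1.3, every visible point lies in a matched set. Proposition 5.1 gives the claim.

(b) Choose a nonzero smooth function $\chi\ge0$ whose support lies in the interior and contains no visible point. Put $g_2=(1+\chi)g_1$. Then $S_{g_2}\ge S_{g_1}$.

If $A$ is regular for $g_1$, then its minimizer is $\Sigma_A$, since $M_1$ is nontrapping. This hypersurface avoids the support of $\chi$, so $S_{g_2}(A)=S_{g_1}(A)$. By Lemma 2.3(b), any region can be approximated by regular regions along a flow, and both functions are continuous along the flow. Hence $S_{g_2}=S_{g_1}$. The metrics are not isometric because their volumes differ. ∎

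*Proof of Corollary 1.2.* A closed minimal hypersurface would touch a level set from one side at a maximum point of $f$. By the maximum principle it would contain a component of that level set. This is impossible, since every such component reaches the boundary. Thus $M_1$ is nontrapping.

The unit vector field $\nabla f/|\nabla f|$ is divergence free. It calibrates $\{f=t\}$, which is therefore a minimizer for $A_t=\partial M\cap\{f\le t\}$. Any other minimizer is calibrated as well. It then has the same contact angle and coincides with $\{f=t\}$.

The function $1/|\nabla f|$ is a Jacobi field on $\{f=t\}$ that is positive up to the boundary. This implies strict stability. Hence all interior points are visible, and boundary points are visible by Lemma 2.3(c). ∎

### 5.3. Three-dimensional balls

We use the following results of White [W1, W2, W4] on a mean convex nontrapping three-dimensional ball; see also [HW, Section 2]. All minimal discs below are embedded and have boundary in $\partial M$.

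- **(D1)** A sequence of minimal discs whose boundaries converge smoothly to an embedded curve has a subsequence converging smoothly to a minimal disc.
- **(D2)** For a generic smooth path of discs $A_t\subset\partial M$, $0\le t\le1$, the pairs $(t,D)$ with $D$ a minimal disc and $\partial D=\partial A_t$ form a compact one-manifold. Its boundary lies over $t=0$ and $t=1$, with an odd number of points over each.
- **(D3)** Minimal surfaces satisfy $\operatorname{area}(D)\le C\operatorname{length}(\partial D)$.

*Proof of Theorem 1.4.* By Lemmas 2.1 and 2.3(c) and Theorem 1.3, the boundary is covered by matched sets. We can therefore identify collars of the two boundaries isometrically. By Proposition 5.1, it suffices to show that each interior point of $M_1$ lies on a minimal disc, and that each minimal disc lies in a matched set.

Let $p$ be an interior point. Take a generic path from a very small round disc $A_0$ to the complement $A_1$ of a very small round disc. By (D3) and the monotonicity formula, the minimal discs bounded by $\partial A_0$ or $\partial A_1$ stay close to their boundaries. Thus $p$ lies outside the set $E$ cut off on the side of $A_t$ when $t=0$, and inside it when $t=1$. By (D2), some arc of minimal discs joins $t=0$ to $t=1$. One disc on this arc contains $p$.

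Now let $D_1\subset M_1$ be a minimal disc. Since $\mathcal D_{g_1}=\mathcal D_{g_2}$, it has a *partner* $D_2\subset M_2$ with the same boundary and contact angle. By unique continuation, the partner is unique and coincides with $D_1$ near the boundary. By (D1) and uniqueness, it depends continuously on $D_1$ in the smooth topology.

Let $M_j'$ be the set of points at distance at least $\varepsilon$ from the boundary, and put $D_j'=D_j\cap M_j'$. For small $\varepsilon$, these are proper discs and $D_1\setminus D_1'=D_2\setminus D_2'$ is an annulus. Dirichlet eigenvalues are strictly monotone in $\varepsilon$. We may therefore assume that zero is not a Dirichlet eigenvalue of the Jacobi operator on either $D_j'$.

With no boundary condition imposed, $L:C^{2,\alpha}(D_1)\to C^{0,\alpha}(D_1)$ is onto, by unique continuation. By the implicit function theorem, any finite set of smooth Jacobi fields is realized as the velocities of a smooth family of minimal discs with boundaries on $\partial M$. Lemma B.1 thus gives a rich family $D_1(s)$ through $D_1$.

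For small $s$, the partner $D_2(s)$ is close to $D_2$ and coincides with $D_1(s)$ up to and slightly beyond $\partial M_1'$. Its inner part $D_2'(s)$ is the unique minimal surface near $D_2'$ with boundary $\partial D_1'(s)$. Hence $D_2'(s)$ depends smoothly on $s$.

The same argument applies to any one-parameter family through $D_1(s)$. It shows that every Jacobi field on $D_1(s)$ has the same Cauchy data on $\partial D_1'(s)$ as some Jacobi field on $D_2'(s)$. The boundary values arising in this way are dense by Lemma B.2. Hence $D_1'(s)$ and $D_2'(s)$ have the same DN map.

Theorem B gives (3.1) with $\kappa=1$. Proposition 4.1, applied in $M_1'$ and $M_2'$, gives an isometry on $\bigcup_sD_1'(s)$ that fixes $\partial M_1'$. Near $\partial M_1'$ this isometry agrees with the identification of the collars. It therefore extends to $\bigcup_sD_1(s)$, which is a matched set containing $D_1$. ∎

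## Appendix A. Unknown topology

Theorem A compares two metrics on one manifold. We remove this restriction by a connected sum construction.

**Lemma A.1.** *Let $(N_j,h_j)$ be compact Riemannian manifolds of dimension $k\ge3$ without closed components. Suppose that they have the same boundary $\gamma$, the same boundary metric, and the same DN map for the Laplace–Beltrami operator. Then there is an isometry $N_1\to N_2$ fixing $\gamma$.*

*Proof.* By boundary determination [LU], the two metrics have the same Taylor series along $\gamma$ in boundary normal coordinates.

Let $Y$ be a connected compact manifold with boundary $\gamma$, for instance the connected sum of the components of a copy of $N_1$. Give $Y$ a metric near its boundary that continues this Taylor series. Then either $N_j$ can be glued smoothly to $Y$ along $\gamma$.

Form the interior connected sum
$$
X=\mathbb B\,\#\,Y'\,\#\,Y''
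$$
of a closed ball $\mathbb B$ with two copies of $Y$. We use the same ball in both copies of $Y$, and two equally oriented balls in $\mathbb B$. Choose a metric on $X$ that equals the chosen one near $\partial Y'$ and $\partial Y''$.

Let $\mathcal N$ be obtained by gluing $N_1$ to $\partial Y'$ and $N_2$ to $\partial Y''$. Let $\mathcal N'$ be obtained by gluing them in the opposite order. Both are smooth compact connected Riemannian manifolds with boundary $\partial\mathbb B$. An isotopy of $\mathbb B$ that exchanges the two balls yields a diffeomorphism $\mathcal N\to\mathcal N'$ equal to the identity near $\partial\mathbb B$.

On either manifold, the energy of a harmonic extension is found by minimizing, over functions on $X$, the energy on $X$ plus the quadratic forms of the DN maps at $\partial Y'$ and $\partial Y''$. These energies agree for $\mathcal N$ and $\mathcal N'$. Theorem A gives an isometry $\Phi:\mathcal N\to\mathcal N'$ fixing $\partial\mathbb B$.

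The restriction $\Phi|_X$ and the inclusion $X\subset\mathcal N'$ are isometric embeddings of a connected manifold that agree on $\partial\mathbb B$. They are therefore equal. It follows that $\Phi$ maps the piece attached to $\partial Y'$ in $\mathcal N$ onto the piece attached to $\partial Y'$ in $\mathcal N'$, and fixes $\partial Y'$. This is the required isometry $N_1\to N_2$. ∎

## Appendix B. Density

Let $L=\Delta_h+P$ have smooth real coefficients on a compact manifold $\Sigma$ without closed components. Extend $L$ to a slightly larger open manifold $\widetilde\Sigma$.

We use the Runge theorem of Lax and Malgrange [La, Ma]. It states that if $K\subset\widetilde\Sigma$ is compact and its complement has no relatively compact component, then every solution of $Lu=0$ near $K$ is a $C^\infty$ limit on $K$ of solutions on $\widetilde\Sigma$.

**Lemma B.1.** *There are solutions $u^1,\dots,u^m\in C^\infty(\Sigma)$ whose span satisfies (R1) and (R2).*

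*Proof.* Every $2$-jet with $Lu(x)=0$ is the jet of a local solution. Apply the Runge theorem to one small ball or to two disjoint small balls. A dense subspace of a finite-dimensional space is the whole space. Thus solutions on $\widetilde\Sigma$ realize all such jets at any one or two points of $\Sigma$.

By compactness, finitely many solutions satisfy (R1) on $\Sigma$. The associated projective map is an immersion, and so it separates distinct nearby points. The remaining pairs of points form a compact set. Finitely many additional solutions separate them, which gives (R2). ∎

**Lemma B.2.** *Let $\Sigma'$ be a smooth compact domain in the interior of $\Sigma$, such that every component of $\Sigma\setminus\Sigma'$ meets $\partial\Sigma$. Suppose that zero is not a Dirichlet eigenvalue of $L$ on $\Sigma'$. Then the restrictions to $\partial\Sigma'$ of smooth solutions on $\Sigma$ are dense in $C^\infty(\partial\Sigma')$.*

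*Proof.* Given $f\in C^\infty(\partial\Sigma')$, solve the Dirichlet problem on slightly larger domains, with $f$ transported along normal geodesics. As these domains shrink to $\Sigma'$, the restrictions of the solutions to $\partial\Sigma'$ converge smoothly to $f$. Each solution is defined near $\Sigma'$, so the Runge theorem applies to it. ∎
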